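# Brownian Brownian motion with reflection at the walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** A disk of mass $M\gg1$ shares a finite horizon Sinai table with one point particle of unit mass. Chernov and Dolgopyat proved that on the time scale $M^{2/3}$ the disk follows a Langevin process, provided that it is stopped before it reaches a wall, the walls are $C^4$, and the diffusion matrix is nonsingular. We remove all three restrictions. For every $C^3$ table the unmodified motion converges, for all times, to a Langevin process with specular reflection. The proof rests on hyperbolic estimates that remain uniform while the gap between the disk and a wall closes into a cusp.

## 1. Introduction

### 1.1. The model

A hard disk $\mathcal P(Q)$ with center $Q$, radius $\mathbf r<1/2$, velocity $V$ and mass $M$ moves in a container $\mathcal D$. So does a point particle with position $q$, velocity $v$ and mass $1$. All collisions are elastic, including those of the disk with the walls, and $|v|^2+M|V|^2=1$.

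Each impact of the particle changes $V$ by $O(1/M)$. If these kicks add up like independent variables, a disk started at rest covers a unit distance in time $M^{2/3}$. On its natural time scale the disk therefore reaches the walls. Our aim is to follow it through these collisions.

### 1.2. The container

Let $\mathcal D=\mathbb T^2\setminus\bigcup_i\mathbb B_i$. We make only the assumptions A1–A3 of [CD]: the finitely many scatterers $\mathbb B_i$ are disjoint, closed and convex with positive curvature; the horizon is finite; and the boundaries are $C^3$.

The *gap* is $h(Q)=\operatorname{dist}(Q,\bigcup\mathbb B_i)-\mathbf r$, and $\mathcal O=\{h>0\}$. A point of $\partial\mathcal O$ is a *corner* if the disk touches $\partial\mathcal D$ at more than one point. The normals at different contacts are different, so two arcs of $\partial\mathcal O$ meet there transversally or with external tangency. Hence there are finitely many corners.

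### 1.3. Billiard approximations

Freezing the disk at $Q\in\mathcal O$ gives a Sinai billiard with collision map $\mathcal F_Q$, invariant probability $\mu^{\rm coll}$ and mean free path $\bar L$. Let $\varphi$ be the angle of reflection and $\mathbf n$ the outer normal of the obstacle. The momentum given to the disk is $\mathcal A=-2\cos\varphi\,\mathbf n$ at collisions with the disk, and $\mathcal A=0$ otherwise. The diffusion matrix is
$$\sigma_Q^2=\bar L^{-1}\sum_{j\in\mathbb Z}\int\mathcal A\otimes(\mathcal A\circ\mathcal F_Q^j)\,d\mu^{\rm coll}.$$
When $h$ is small, the table has a narrow *neck* between the disk and the wall, in which the particle makes long series of collisions. At $h=0$ the neck becomes two cusps with a common *vertex*.

## 2. Statement of results

### 2.1. Heavy disk reflected by the walls

The limit is described by
$$d\mathbf Q=\mathbf V\,d\tau,\qquad d\mathbf V=\sigma_{\mathbf Q}\,d\mathbf B\ \text{ in }\mathcal O,\qquad \mathbf V\mapsto\mathbf V-2\langle\mathbf V,\nabla h\rangle\nabla h\ \text{ on }\partial\mathcal O, \tag{2.1}$$
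where $\mathbf B$ is a planar Brownian motion. A solution is required to meet $\partial\mathcal O$ at a locally finite set of times, transversally and away from the corners.

**Theorem 1.** *Assume A1–A3, and let $Q_0\in\mathcal O$, $\mathbf V_0\in\mathbb R^2$.*

*(a) Equation (2.1) has a weak solution from $(Q_0,\mathbf V_0)$, defined for all $\tau\ge0$ and unique in law.*

*(b) Let $Q(0)=Q_0$ and $V(0)=M^{-2/3}\mathbf V_0$. Let the initial position and direction of the particle have a fixed law, under which the direction has a conditional density given the position. Then, as $M\to\infty$,*
$$\bigl(Q(\tau M^{2/3}),\ M^{2/3}V(\tau M^{2/3})\bigr)_{\tau\ge0}$$
*converges weakly to this solution in the Skorokhod topology.*

The proof also shows that, with probability tending to one, the motion is well defined on any bounded interval of $\tau$.

### 2.2. The diffusion matrix

Put $H=1+|\ln h|$. Let $x(Q)$ be the minimum of $1$ and the distance from $Q$ to the corners.

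**Theorem 2.** *Under A1–A3, the matrix $\sigma_Q^2$ is continuous and positive definite on $\mathcal O$. Outside any neighborhood of the corners it is uniformly positive definite, up to $\partial\mathcal O$. Moreover $|\sigma_Q^2|\le CH^3/x(Q)$.*

### 2.3. Comparison to previous works

The closest result is Theorem 2 of Chernov and Dolgopyat [CD]. There the disk is stopped when $h$ reaches a fixed $\delta_0>0$, the walls are $C^4$ (their A3′), and $\sigma_Q^2>0$ is a hypothesis (their A4). They expected A4 to hold for typical tables, and they list the collision with the wall as their first open problem [CD, §9.1]. We know of no earlier result that follows the disk through such a collision. Standard pairs, comparison with the frozen billiard by shadowing, and the martingale scheme are taken from [CD].

Fixed tables with cusps were studied by Machta [Ma], Řeháček [R], Chernov and Markarian [CM2], and Bálint, Chernov and Dolgopyat [BCD]. We borrow from them the adiabatic invariant and the treatment of a passage through a cusp as a single step. In a 2010 Bristol lecture, Bálint reported work in progress with Chernov and Dolgopyat on the blow-up of the variance in a narrow tunnel.

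Our norms are a simplified form of those of Demers and Zhang [DZ], and the Appendix adapts Sinai's proof of local ergodicity. Nondegeneracy uses the Fourier argument of Guillemin and Kazhdan [GK]. The favorable sign of its boundary term at convex obstacles is known from [E, IS]. Uniqueness at the wall uses the generalized coupling of Kulik and Scheutzow [KSc].

## 3. Plan of the proofs

### 3.1. General strategy

A passage through the neck with $n$ collisions expands unstable curves by at least $n^{1+\eta}$, for some $\eta>0$. This gives a growth lemma and a rate of mixing that are independent of $h$.

Passages much longer than $h^{-1/2}$ are very rare. We deduce that the mean force on the disk is $O(M^{-2/3}h^{-3/2})$, up to logarithms. The disk crosses the layer $\{h\le a\}$ in time $O(aM^{2/3})$, so this force is negligible for $h\ge M^{-2/5}$. The remaining layer is crossed too quickly to matter. Lastly, $\sigma_Q^2$ is regular enough along the wall for the limit process to have only one way of leaving it.

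Besides standard probability and ergodic theory, we use three published results.

* **(E1)** The stable and unstable foliations of a hyperbolic billiard with piecewise $C^3$ boundary are absolutely continuous [KSt]. Thus a null set has zero length in almost every leaf, and the leaves through a set of zero length on a transversal cover a null set.
* **(E2)** For $Q\in\mathcal O$ the Birkhoff sums of $\mathcal A$ obey the invariance principle. Their maximum over $n$ collisions is $O(\sqrt n)$ in every $L^p$, $p<\infty$ [CM1, Ch. 7], [MT].
* **(E3)** If $\sigma$ is bounded, continuous and invertible, the system $dQ=V\,d\tau$, $dV=\sigma(Q)\,dB$ is well posed in law. Near the starting point its expected occupation measure is absolutely continuous [P, §2 and §3.2].

### 3.2. Precise definitions

Put $\epsilon=M^{-2/3}$. Constants, including those in $\lesssim$ and $\asymp$, may depend on the table and on the parameters $d_0,\delta$ below, but not on $M$. *Obstacles* are the scatterers and the disk. Orbit segments are lifted to the plane.

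**Systems.** The collision law is homogeneous in the velocities. An orbit is therefore determined by $q$, the direction $\theta$ of $v$, the slow variable $w=(Q,U)$ with $U=V/|v|$, and the parameter $m=1/(M+1)$. We allow all values $0\le m\le1/M$ and $|U|\lesssim\epsilon$. The *frozen* billiard, $m=0$ and $U=0$, is considered for all $Q\in\bar{\mathcal O}$. When it is studied alone we put $M=\infty$ and $\epsilon=0$.

**Steps.** Fix a small $d_0$ and a position $Q_*$, and let $|Q-Q_*|\le d_0/2$. Consider the points at distance at least $3d_0$ from the obstacles of $Q_*$. Cover them by finitely many numbered disks of radius $d_0/4$ centered at such points, called *markers*. The *section* of the marker with center $o$ consists of the states with $q=o+p(-\sin\theta,\cos\theta)$, $|p|<d_0/4$. Its coordinates are $(\theta,p,w)$.

A *step* $F$ starts on a section. It ends on the first flight that follows a collision and meets a marker, on the section of the lowest numbered marker met by that flight. A flight that misses all markers has length $O(\sqrt{d_0})$. So if a step has $n>1$ collisions, they alternate between the disk and one scatterer. Its first and last flights are longer than $d_0$.

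Let $c_k=\cos\varphi_k$ at the $k$th collision, computed in the rest frame of the obstacle. Let $l_k$ be the length of the next flight, $t$ the length of the step, and $A=-2\sum c_k\mathbf n_k$, summed over the collisions with the disk.

Given a *cap* $N\le M^{1/4}$, a step is *regular* if $n\le N$ and all $c_k\ge M^{-3/8}$. Caps are always chosen so that the gap cannot be halved during $N$ collisions. The frozen billiard needs no cap.

The frozen step is denoted by $T=T_Q$. It preserves the normalized measure $\mu=\mu_Q\propto d\theta\,dp$ on the flights that meet a marker, each represented on its lowest numbered section. We have $\mu(A)=0$.

**Standard pairs.** Put $|(dQ,dU)|_*=|dU|+|dQ|/C_1$. A *standard curve* $W$ is a $C^2$ graph $\theta\mapsto(p,w)$ in a section, over an interval of length $|W|\le\ell_0$, such that
$$d_0\le p'\le R_0,\quad|p''|\le K_0,\quad|(Q'+pU,U')|_*\le\epsilon M^{-1/20},\quad|w''|_*\le M^{-1/4}. \tag{3.1}$$
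Here $C_1,R_0,K_0$ are large and $\ell_0$ is small.

A *standard pair* is such a curve with a measure $\rho\,d\theta$. We put $Z=\operatorname{Var}\rho$, extending $\rho$ by zero, so that $\sup|\rho|\le Z$. A *standard family* $\nu$ is a sum or integral of pairs. Its $Z(\nu)$ and its mass $|\nu|$ are the corresponding sums of $Z$ and $\int|\rho|$. Foliating the support of $\mu_Q$ by segments represents it as a family with bounded $Z$.

The *pieces* of $W$ are the maximal arcs on which the step is regular and no flight is tangent to an obstacle or a marker. The family $F\nu$ consists of their images. Images longer than $\ell_0$ are cut at points where $|\rho|$ is at most its local average. This adds $O(|\nu|)$ to $Z$.

### 3.3. Key technical results

Throughout, $\lambda$ denotes a constant less than $1$.

**Proposition 3.1 (Propagation).** *The family $F\nu$ is standard and $Z(F\nu)\lesssim Z(\nu)$. For some fixed $j_0$,*
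$$Z(F^{j_0}\nu)\le\tfrac12Z(\nu)+C|\nu|.$$
*In particular $Z(F^j\nu)\lesssim\lambda^jZ(\nu)+|\nu|$.*

**Proposition 3.2 (Comparison).** *Let $\ell$ be a standard probability pair with $h\ge M^{-2/5}$. Let $\bar\ell$ be the frozen pair with the same $p$ and $\rho$, the disk being at one of its positions on $\ell$. Let $N\asymp h^{-1/2}\ln^2M$ and $\mathbf L\le\ln^3M$. Let $G$ be a product of $r\le2$ factors, each a component of $A$ or $t$ in one of the first $\mathbf L$ steps. Set $G=0$ unless all these steps are regular. Then*
$$|\mathbb E_\ell G-\mathbb E_{\bar\ell}G|\lesssim Z(\ell)\,\epsilon N^{2+r}\ln^CM .$$

Write $\mathcal Tg=g\circ T_Q$ and $\mathcal R=(1+\mathcal T)/2$.

**Proposition 3.3 (Equidistribution).** *Let $Q_*\in\bar{\mathcal O}$. There are $\alpha>0$ and a norm on functions on the sections such that, uniformly for $Q\in\bar{\mathcal O}$ near $Q_*$:*

*(a) $|\nu(g)|\le\|g\|\,|\nu|^\alpha Z(\nu)^{1-\alpha}$ and $\|\mathcal T^jg\|\lesssim\|g\|$.*

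*(b) $\|A\|+\|t\|\lesssim1$. For $f=A^{\otimes r}1_{n\le k}$, $r\le2$, we have $\|f\,\mathcal Tg\|\lesssim k^r\|g\|$.*

*(c) If the interior of the table $\mathcal D\setminus\mathcal P(Q_*)$ is connected, then $\|\mathcal R^jg-\mu_Q(g)\|\lesssim\lambda^j\|g\|$.*

The hypothesis of (c) can fail only at a corner.

## 4. Standard pairs and equidistribution

### 4.1. Expansion in the neck

Given a step and a slope $R\in[d_0,R_0]$, define the Jacobi function $J$ by $J(0)=R$, $\dot J(0)=1$. It is linear between collisions. At collision $k$ its derivative increases by $a_kJ_k$, to the value $\dot J_k$. Here $a_k\asymp1/c_k$ is twice the curvature times the relative speed, divided by $c_k$. Put
$$\Lambda=\dot J_n,\qquad\Gamma=\sum_kJ_k/c_k^2 .$$
Then
$$J\lesssim\dot J,\qquad\sum_kJ_k/c_k\lesssim\Lambda,\qquad\lambda^{-1}\le\Lambda\lesssim\Gamma\lesssim\Lambda^2 .$$

**Lemma 4.1.** *Let an orbit leave a section and make $n\le N$ collisions, alternately with two obstacles, with all $c_k\ge M^{-3/8}$.*

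*(a) $\sum_{k<n}\sqrt{l_k}\lesssim\ln\Lambda$. Hence $(n-1)\sqrt h\lesssim\ln\Lambda$, and $t\lesssim\ln\Lambda$ for a step.*

*(b) If $n\ge2$, then $c_1,c_2\lesssim l_1$. For $1<k<n$ the numbers $c_{k\pm1},l_{k-1},l_k$ are $O(c_k)$. For $2\le k\le n-2$ we have $l_kc_k^2\asymp c_2^3$.*

*(c) For some $\eta\in(0,1)$ we have $J_n\gtrsim n^\eta$ and $\Lambda\gtrsim n^{1+\eta}$.*

*Proof.* (a) A flight and the following collision multiply $J\dot J$ by at least
$$(1+l_k\dot J/J)(1+a_{k+1}J/\dot J)\ge(1+\sqrt{a_{k+1}l_k})^2.$$

(b) Put $\psi_k=\pi/2-|\varphi_k|\asymp c_k$. Consider the triangle formed by the collision points $k-1,k,k+1$, in the rest frame of the obstacle that carries its base. Its apex angle is $\pi-2\psi_k+O(\epsilon)$. Each base angle $\alpha^\pm$ is $\psi_{k\pm1}$ or its supplement, plus the angle between the tangent and the base. These last two angles are comparable to the length of the base. Calling their sum $\beta_k$, we get
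$$\psi_{k-1}+\psi_{k+1}+\beta_k\le\alpha^-+\alpha^+=2\psi_k+O(\epsilon). \tag{4.1}$$
This gives $c_{k\pm1}\lesssim c_k$. It also gives $l_{k-1},l_k\lesssim c_k$, because the base is the longest side when $c_k$ is small.

Divide (4.1) by $\psi_k$ and sum. Since $\psi_{k+1}/\psi_k+\psi_k/\psi_{k+1}\ge2$,
$$\sum_{1<k<n}\beta_k/\psi_k\le2+O(\epsilon NM^{3/8})\le3 .$$
The law of sines gives $l_{k-1}\sin\alpha^-=(1+O(\epsilon))\,l_k\sin\alpha^+$. For $3\le k\le n-2$ we have $\sin\alpha^\pm\asymp c_k$ and $\sin\alpha^\pm=c_{k\pm1}+O(\beta_k)$. So $\ln(l_kc_kc_{k+1})$ changes by $O((\beta_k+\epsilon)/\psi_k)$ from $k-1$ to $k$. Therefore $l_kc_k^2\asymp l_2c_2^2$.

Each obstacle contains a disk of fixed radius tangent at any given boundary point. The disks at the two ends of a flight have disjoint interiors. Expanding the squared distance between their centers gives the first of the inequalities
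$$|\mathbf n_k+\mathbf n_{k+1}|^2\lesssim l_k(l_k+c_k+c_{k+1}),\qquad|c_{k+1}-c_k|\le|\mathbf n_k+\mathbf n_{k+1}|+O(\epsilon). \tag{4.2}$$
The second follows by projecting the normals on the flight.

Let $\bar c=\max(c_1,c_2)$, and suppose $l_1=\kappa\bar c$ with $\kappa$ small. By (4.2), the incoming direction has component at least $\bar c/2$ along $\mathbf n_2$. Take the point of the incoming flight at distance $\sqrt\kappa\,\bar c$ before the first collision. It lies within $2\sqrt\kappa\,\bar c$ of the second collision point, at depth at least $\sqrt\kappa\,\bar c^2/3$ below the tangent there. So it is inside the second obstacle, which is impossible. Thus $l_1\gtrsim\bar c$.

Finally, suppose $l_2\le l_1/3$. Then the base of the triangle with apex $2$ has length $\gtrsim l_1\asymp c_2$. Both $\sin\alpha^\pm$ are then $\asymp c_2$, so $l_2\asymp l_1$. In every case $l_2\asymp c_2$.

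(c) By (4.2) and (b), $|c_{k+1}-c_k|\lesssim\sqrt{c_2^3/c_k}+\epsilon$. Since $N\epsilon\ll c_2$, this gives $c_k\lesssim c_2k^{2/3}$, and then $l_k\gtrsim c_2k^{-4/3}$. Hence
$$J_{k+1}-J_k\gtrsim l_k\sum_{k/2\le j\le k}J_j/c_j\gtrsim J_{\lceil k/2\rceil}/k .$$
So $J_{4k}/J_k$ is bounded below by a constant greater than $1$, and $J_k\gtrsim k^\eta$. Lastly $\Lambda\gtrsim\sum J_k$. ∎

### 4.2. Unstable vectors

For $y=(d\theta,dp,dw,dm)$ put $|y|=|d\theta|+|dp|+N|dw|+N^2|dm|$. A superscript $+$ refers to the end of the step, and $R^+$ is the final value of $J/\dot J$.

**Lemma 4.2.** *For a regular step:*

*(a) $|DF\,y|\lesssim\Lambda|y|$, $\ |D^2F(y,y')|\lesssim\Lambda\Gamma|y||y'|$, and $|dA(y)|+|dt(y)|\lesssim n\Lambda|y|$.*

*(b) If $d\theta=0$, then*
$$|dp^+-R^+d\theta^+|\le|dp|/\Lambda+O\bigl(tN(|dw|+N|dm|)+N\epsilon\Lambda|y|\bigr),$$
$$dw^+=(dQ+t\,dU,\ dU)+O(tN|dm|+\epsilon\Lambda|y|).$$

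*(c) The conditions (3.1) are preserved. Along a standard curve, $|d\theta^+/d\theta|=(1+o(1))\Lambda$ and $|d^2\theta^+/d\theta^2|\lesssim\Lambda\Gamma$.*

*Proof.* Normalize the initial speed to $1$ and compare orbits at equal times, extending free motion linearly. Reflection from an obstacle at rest is then a map $S$. It reflects $q$ and $v$ in the tangent at the point $\gamma(r)$ where the line $q+sv$ enters the obstacle. With $\mathbf x=(q,v)$ and $\mathbf X=(Q,V)$, a collision with the disk reads
$$\mathbf x\mapsto\mathbf x+(1-m)\Delta,\qquad\mathbf X\mapsto\mathbf X-m\Delta,\qquad\Delta=(S-\mathrm{id})(\mathbf x-\mathbf X). \tag{4.3}$$

Measure variations by $\|(dq,dv)\|=\max(|dq|/J,|dv|/\dot J)$. Up to an orthogonal reflection, $DS$ adds $a_k\langle dq,e\rangle e$ to $dv$, where $e$ is a unit normal to the relative velocity. Hence $\|DS\|\le1$.

Differentiating $q+sv=\gamma(r)$ at $s=0$ gives
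$$|dr|+|ds|\lesssim|dq|/c_k,\qquad|d^2r|\lesssim|dq|^2/c_k^3+|dq||dv|/c_k^2 .$$
The reflected position $q+2\langle\gamma-q,\mathbf n\rangle\mathbf n$ is stationary in $r$ at $q=\gamma(r)$, so its second variation is only $O(|dq|^2/c_k^2)$. Therefore
$$\|D^2S\|\lesssim J_k/c_k^2 . \tag{4.4}$$

(a) The quantity $\|d\mathbf x\|+N\|d\mathbf X\|+N^2|dm|$ does not grow during flights. By (4.3) and $N^2m\le1$, a collision multiplies it by at most $1+O(1/N)$. So it remains $O(|y|)$. The second variation solves the same linear equation with the sources (4.4), so its norm is $O(\Gamma|y||y'|)$. On the sections $J\asymp\dot J$, and the first two bounds follow. The third follows from $|dr_k|\lesssim|y|J_k/c_k$ and $|d\varphi_k|\lesssim|y|\dot J_k$.

(b) By (4.3), $d\mathbf X$ is the sum of three terms: its free evolution, a term of length $O(tN|dm|)$, and a term of norm $O(Nm|y|)=O(\epsilon|y|)$. Passing to the section changes it by $O(\epsilon\Lambda|y|)$. This proves the second formula.

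For the first, put $\omega=\dot J\,dq_\perp-J\,dv_\perp$, where $\perp$ denotes the component normal to $v$. It is conserved in flight. It would be conserved up to sign by $DS$ if $e$ were normal to $v$, and $e$ is within $O(\epsilon)$ of that direction. So one collision changes $|\omega|$ by
$$O\bigl(\epsilon\Lambda^2|y|+\Lambda t(|dw|+N|dm|)\bigr).$$
Initially $|\omega|=|dp|$. At the end $|\omega|=\Lambda|dp^+-R^+d\theta^+|+O(N\epsilon\Lambda^2|y|)$.

(c) Add $p$ times the flow vector to the tangent vector of the curve. Then $dq\perp v$ and $d\mathbf X=(Q'+pU,U')$. The vector $\pm(J,\dot J)v^\perp$ solves the linearized equation with an error of norm $O(\epsilon)$ per collision. Hence
$$\|d\mathbf x\mp(J,\dot J)v^\perp\|\lesssim N\epsilon . \tag{4.5}$$
This gives the expansion factor and the new slope $R^++O(N\epsilon)\in[d_0,R_0]$.

Since $t\lesssim\ln\Lambda$, free evolution followed by division by $\Lambda$ is a uniform contraction for $|\cdot|_*$ if $C_1$ is large. The other contributions to the third quantity in (3.1) are $O(Nm+N\epsilon^2)=o(\epsilon M^{-1/20})$.

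The second variation along the curve has norm $O(\Gamma+K_0)$, and $\Gamma\lesssim M^{3/8}\Lambda$. After reparametrization by $\theta^+$, the contributions to $w''$ other than free evolution are therefore $O(\epsilon M^{3/8})=o(M^{-1/4})$.

To bound $p''$, apply the computation in (b) to the second variation. Initially $|\omega|\le K_0+C$, and the sources (4.4) add $O(\sum(J_k/c_k)^2\dot J_k)=O(\Lambda^3)$. The new $|p''|$ is thus at most $\lambda K_0+C+O(N\epsilon M^{3/8})$. This is at most $K_0$ if $K_0$ is large. ∎

### 4.3. Unstable curves

**Lemma 4.3.** *Let $W$ be a standard curve, with lengths and integrals taken in $\theta$.*

*(a) At most $Ck$ pieces have $n\le k$. Every end of a piece interior to $W$ is a simple zero of a $C^1$ function $\mathfrak b$ of the state, with $|d\mathfrak b(y)|\lesssim|y|\,|\mathfrak b'|$, where $\mathfrak b'$ is the derivative along $W$.*

*(b) The points whose step begins with $k\le N$ regular collisions have length $\lesssim\min(k^{-1-\eta},e^{-k\sqrt h/C})$. Those with $c_k<M^{-3/8}$ for some $k\le N$ have length $\lesssim NM^{-3/4}$.*

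*(c) For $L\ge1$, on the regular part of $W$,*
$$\int_{\Lambda>L}\frac\Gamma\Lambda\lesssim L^{-\eta/3},\qquad\int_{\Lambda\le L}\Gamma\lesssim N\ln(2L),\qquad\int\Lambda\lesssim N .$$

*Proof.* Fix the first two obstacles, for which there are boundedly many choices. Ignore the other obstacles and the markers. Let $I_k$ be the set on which the orbit then makes $k$ collisions with all $c_j\ge M^{-3/8}$.

By (4.5), $\varphi_k$ is monotone on each component of $I_k$, with $|\varphi_k'|\asymp\dot J_k$. So the next flight turns through a bounded angle on that component. At a tangency with a convex body, its impact parameter has derivative $\pm(1+o(1))J$. The flight therefore crosses each tangent direction in the sense in which it is turning. Hence a component of $I_k$ contains $O(1)$ tangencies of this flight with obstacles and markers.

For $k\ge2$, a component of $I_k$ contains at most one component of $I_{k+1}$. Indeed, the reversed incoming direction points at the other obstacle. To leave that obstacle on one side and return on the other, the outgoing direction would have to become opposite to it. But the angle between the two is $2|\varphi_k|+O(\epsilon)<\pi$.

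So every $I_k$ has $O(1)$ components, which gives the count in (a). The function $\mathfrak b$ is an impact parameter or $c_k-M^{-3/8}$. Its bound follows from (4.5) and the proof of Lemma 4.2(a).

Part (b) follows from $|\varphi_k'|\asymp\dot J_k\gtrsim1/c_k$ and Lemma 4.1.

For (c), use $\dot J_k\,d\theta\asymp|d\varphi_k|$ and $J_kc_k^{-2}d\theta\lesssim|d\varphi_k|/c_k$. With $L_k=\max(L,k^{1+\eta})$, the first integral is at most a constant times
$$\sum_k\int_0^1\frac{dc}{c\max(L_k,1/c)}\lesssim\sum_k\frac{\ln(2L_k)}{L_k}\lesssim L^{-\eta/3}.$$
In the second, $c_k\gtrsim1/L$, so each $k\le N$ contributes $O(\ln2L)$. In the third, each contributes $O(1)$. ∎

### 4.4. Growth: proof of Proposition 3.1

Put $\phi=|d\theta^+/d\theta|^{-1}$, so that $|\phi'|\lesssim\Gamma/\Lambda$. The image of a piece $I$ has variation at most $\vartheta_IZ$, where $\vartheta_I=\sup_I\phi+\operatorname{Var}_I\phi$. By Lemmas 4.1(c) and 4.3, $\sum\vartheta_I\le C_0$. Call $I$ *mild* if $\Lambda\le L$ somewhere on it. The other pieces contribute $O(L^{-\eta/3})$ to this sum.

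Fix $j$, then $L$, and first let $W$ be very short, depending on $j$ and $L$. Consider the pieces of $F^j$. Those that pass through a non-mild piece contribute $O(jC_0^jL^{-\eta/3})Z+O_j(|\nu|)$.

On the others $\Lambda\lesssim L$ in every step, because $|\phi'|\lesssim1/\phi$. So they have boundedly many collisions, all with $c_k\gtrsim1/L$. The collision sequences of any two of them agree as far as both are defined. Indeed, up to a first discrepancy the two orbits are very close. At the discrepancy both lines would cross both obstacles along chords of definite length, hence in the same order.

These pieces therefore follow a single sequence of reflections, which extends to all of $W$ with bounded second derivatives. Each of its flights produces $O(1)$ cuts. So at most $Ck$ of these pieces have at most $k$ collisions in all, with $C$ independent of $j$ and $L$. A piece with $k$ collisions expands by at least $\lambda^{-j}$, and also by $\gtrsim(k/j)^{1+\eta}$. Its expansion factor is almost constant. Their total contribution is thus at most
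$$CZ\sum_k\min\bigl(\lambda^j,(j/k)^{1+\eta}\bigr).$$
Choose $j=j_0$ to make this at most $Z/4$, and then choose $L$ large.

A general density is a sum of densities with very short supports, at the cost of adding $O(|\nu|)$ to the variation. Cutting long images also costs $O(|\nu|)$. ∎

### 4.5. Perturbative analysis: proof of Proposition 3.2

Let $w_*$ be the slow variable of $\bar\ell$. For $z\in[0,1]$ take the system with parameter $zm$ and the pair with slow variable $w_*+z(w-w_*)$. Each of these pairs is standard, so Proposition 3.1 applies for every $z$. Also $|\partial_z|\lesssim N\epsilon$.

Let $\theta_j(\theta,z)$ be the direction after $j$ steps, and $\Lambda_j=|\partial_\theta\theta_{j+1}/\partial_\theta\theta_j|$. Write $\mathrm{lg}$ for a fixed power of $\ln M$, which may change from line to line. We work where all $\Lambda_j\le\bar\Lambda:=(N\epsilon\ln^{C_2}M)^{-1}$, with $C_2$ large.

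*The shadowing field.* Write the $j$th image of a vector $y$ as a multiple of the tangent to the image curve, plus a remainder $r_j$ with $d\theta=0$. Summing Lemma 4.2(b) over the steps gives
$$\max|r_j|\le\mathrm{lg}\cdot\bigl(|y|+N\epsilon\bar\Lambda\max|r_j|\bigr).$$
For large $C_2$ this yields $|r_j|\le\mathrm{lg}\,|y|$. Each step multiplies the tangential coefficient by $\pm\Lambda_j$ and adds $O(\Lambda_j|r_j|)$. Consequently, derivatives from step $i$ to step $j$ have norm at most $\mathrm{lg}\,\Lambda_i\cdots\Lambda_{j-1}$.

Define $Y=\partial_z+\xi\,\partial_\theta$ by $Y\theta_{\mathbf L}=0$. Solving the recursion for the tangential coefficient backwards shows that all images of $Y$ have norm at most $\kappa=N\epsilon\,\mathrm{lg}$.

Let $\Xi_j$ be the Hessian of $\theta_j$ evaluated on $(\partial_\theta,Y)$. By Lemma 4.2(a) and the chain rule,
$$|\Xi_j|\le\mathrm{lg}\,\kappa\,|\partial_\theta\theta_j|\sum_i\Gamma_i .$$
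Now $\partial_\theta\xi=-\Xi_{\mathbf L}/\partial_\theta\theta_{\mathbf L}$ and $Y\ln|\partial_\theta\theta_j|=\Xi_j/\partial_\theta\theta_j$. Hence
$$|\partial_\theta\xi|+\sum_j|Y\ln\Lambda_j|\le\mathrm{lg}\,\kappa\sum_i\Gamma_i . \tag{4.6}$$

*Integration by parts.* Let $\chi=\prod_j\chi_0(\Lambda_j/\bar\Lambda)$, where $\chi_0$ is smooth, equals $1$ below $1/2$, and vanishes above $1$. By Lemma 4.3(c), inserting $\chi$ changes the expectations by at most $\mathrm{lg}\,ZN^{r+1}/\bar\Lambda$, which is admissible.

Apply the divergence theorem to $\chi G\rho\,Y$ on the regions swept by the pieces of $F^{\mathbf L}$. We have $|G|\lesssim N^r$ and $|YG|\lesssim\kappa N^r\sum\Lambda_j$. By (4.6) and Lemma 4.3(c), the interior terms are at most $\mathrm{lg}\,\kappa N^{r+1}Z$.

Consider a boundary $\{\mathfrak b=0\}$ arising in step $j$. The flux through it, per unit of $z$, is at most
$$|G|\,\rho\,|Y\mathfrak b|/|\partial_\theta\mathfrak b|\lesssim\kappa N^r\rho/|\partial_\theta\theta_j| .$$
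Here $\rho/|\partial_\theta\theta_j|$ is the density of the $j$th image, and each image curve carries $O(N)$ such points. The boundary terms are therefore also at most $\mathrm{lg}\,\kappa N^{r+1}Z$. ∎

### 4.6. Equidistribution: proof of Proposition 3.3

Two frozen pairs are *matched at distance $\mathsf d$* if they lie in one section over the same interval, have the same density, and satisfy $\sup|p-\tilde p|\le\mathsf d$.

**Lemma 4.4.** *There is $\gamma>0$ with the following property. Let $j\le j_0$, and let two nonnegative pairs be matched at a small distance $\mathsf d$. Then their images under $T^j$ are families matched at distance $\lambda\mathsf d$, plus signed remainders of mass $O(\mathsf d^\gamma Z)$ and variation $O(Z)$. The matched families obey the bounds of Proposition 3.1.*

*Proof.* Let $L$ be a small power of $1/\mathsf d$. Replace the density $\rho^+$ of the first image by $(\rho^+-\sup\rho/L)_+$. This does not increase its variation, and it retains only points with expansion less than $L$. At most $L^C$ pieces remain. Delete a neighborhood of length $L^{-C-1}$ of each of their ends. By Lemma 4.3, the mass lost is at most $Z$ times a negative power of $L$.

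The map $T^j$ is smooth in the coordinate rectangle spanned by two points of one piece. To see this, deform the arc between them through increasing curves. A first tangency would be a nonsimple zero of an impact parameter, which cannot occur on an increasing curve. By Lemma 4.2(a), each retained point is therefore the center of a ball of radius $L^{-C'}$ on which $T^j$ has $C^2$ norm at most $L^{C'}$.

Follow the level curves of $\theta_j$ from the first curve to the second. Since $T$ preserves area, the resulting image points are within $\lambda\mathsf d$ of each other. At retained points the bound on $p''$ gives $|p'-\tilde p'|\lesssim\sqrt{\mathsf d}$. So the two image densities differ there by $O(L^{C''}\sqrt{\mathsf d}\,Z)$ in $L^1$. ∎

Put $\alpha=\eta/3$ and
$$|g|_0=\sup_W\Bigl|\int_Wg\Bigr|,\qquad\|g\|_s=\sup_W\frac{|\int_Wg|}{|W|^\alpha},\qquad\|g\|_u=\sup\frac{|\int_Wg-\int_{\tilde W}g|}{\mathsf d^{\alpha\gamma}} .$$
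The last supremum is over curves matched at a small distance $\mathsf d$. Let $\|g\|=\|g\|_s+\|g\|_u$, and complete the space of bounded functions of finite norm.

Decomposing densities into indicators of intervals and using Hölder's inequality gives
$$|\nu(g)|\le|g|_0Z(\nu),\qquad|\nu(g)|\le\|g\|_s|\nu|^\alpha Z(\nu)^{1-\alpha}.$$
Apply these to the $j$th image of $W$, for which $Z\lesssim\lambda^j+|W|$. Use the second inequality if $|W|\le\lambda^j$ and the first otherwise. Together with an iteration of Lemma 4.4, this gives
$$|\mathcal T^jg|_0\lesssim|g|_0,\qquad\|\mathcal T^jg\|_s\lesssim\lambda^j\|g\|_s+|g|_0,\qquad\|\mathcal T^jg\|_u\lesssim\lambda^j\|g\|_u+\|g\|_s .$$
Consequently
$$\|\mathcal T^jg\|+\|\mathcal R^jg\|\lesssim\lambda^j\|g\|+|g|_0 . \tag{4.7}$$
This proves (a).

By Lemma 4.2(a), the function $f$ in (b) is bounded by $O(k^r)$ and is $O(k^r)$-Lipschitz along image curves. At matched points it differs by $O(k^r\mathsf d^\gamma)$. So it can be included in the densities, which gives $\|f\,\mathcal Tg\|\lesssim k^r\|g\|$.

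For $A_{(k)}=A1_{k\le n<2k}$, Lemma 4.3(b) gives $|\int_WA_{(k)}|\lesssim\min(k^{-\eta},k|W|)$. The difference of its integrals over matched curves is $\lesssim\min(k^{-\eta},k\mathsf d^\gamma)$. Hence $\|A_{(k)}\|\lesssim k^{\alpha-(1-\alpha)\eta}$, which is summable over dyadic $k$. The same argument applies to $t$.

For (c), by (4.7) it suffices to prove the following. For each $\varepsilon>0$ there are $j$ and a neighborhood of $Q_*$ in which
$$|\mathcal R^jg-\mu_Q(g)|_0\le\varepsilon\|g\| .$$
By the Arzelà–Ascoli theorem, applied to the functions $W\mapsto\int_Wg$, the unit ball is totally bounded for $|\cdot|_0$. So we may fix one bounded $g$. Averaging over translates of a curve gives, for every $g'$,
$$|g'|_0\lesssim\mathsf d^{\alpha\gamma}\|g'\|+\mathsf d^{-1}\|g'\|_{L^1}.$$
The map $T_{Q_*}$ is ergodic by Corollary A.2, so $\mathcal R_{Q_*}^jg\to\mu_{Q_*}(g)$ in $L^1$. For fixed $j$, the function $\mathcal R_Q^jg$ is $L^1$-continuous at $Q_*$, because $T_Q\to T_{Q_*}$ locally in $C^1$ on an open set of full measure. Thus $\mathcal R_Q^jg$ is $|\cdot|_0$-close to a constant. Integration against $\mu_Q$ identifies the constant. ∎

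## 5. Regularity of the diffusion matrix

The matrix $\sigma_Q^2$ does not depend on the markers. Near a given $Q_*$ we may therefore take $d_0$ so small that steps with $n>1$ occur only near the vertices of the table of $Q_*$. We do so in §§5.2–5.4.

### 5.1. Growth near the wall

Let $Q\in\mathcal O$. We first show that
$$\mu(n^2)\lesssim H^2 . \tag{5.1}$$
Let $D_k$ be the distance from the $k$th collision point to the other obstacle. For $2\le k\le n-2$, the inscribed disk at the next collision gives $D_k\lesssim l_kc_k$. Hence $c_2^3\gtrsim D_kc_k$. By Lemma 4.1, $(n-3)c_2^{3/2}\lesssim\ln\Lambda$. Therefore
$$n^2\lesssim1+\ln\Lambda\sum_k(D_kc_k)^{-1/2}.$$
Integrating the sum against $\mu$ gives an integral against the collision measure $\cos\varphi\,dr\,d\varphi$. This integral is $\lesssim\int(h+r^2)^{-1/2}dr\lesssim H$. The set $\{\ln\Lambda>CH\}$ is negligible by Lemma 4.3. This proves (5.1).

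Since $\Lambda\gtrsim e^{n\sqrt h/C}$, the sums in §4.3 converge even with an extra factor $k$. So the signed family $T(A\mu)$ has mass $O(1)$ and $Z\lesssim h^{-C}$.

Now let $Q$ be near a point $Q_*$ whose table is connected. By (5.1) and Proposition 3.3,
$$|\mu(A\otimes\mathcal T^i\mathcal R^jA)|\lesssim\min(H^2,h^{-C}\lambda^j),\qquad i\ge1 . \tag{5.2}$$
Put $g_1=\frac12\sum_{j\ge0}\mathcal R^jA$ and $g_2=\frac14\sum_{j\ge0}(j+1)\mathcal R^jA$. Then $(1-\mathcal T)g_1=A$ and $(1-\mathcal T)g_2=g_1$, so that
$$\sum_{i<k}(k-1-i)\mathcal T^iA=kg_1-(1-\mathcal T^k)g_2 .$$
For $S_k=\sum_{i<k}A\circ T^i$ we obtain
$$\mu(S_k\otimes S_k)=k\Sigma_Q+O(H^4),\qquad\Sigma_Q=\mu(A\otimes A)+2\operatorname{Sym}\mu(A\otimes\mathcal Tg_1)=O(H^3). \tag{5.3}$$

The sum $S_k$ is a Birkhoff sum of $\mathcal A$ over $(1+o(1))k\mu(n)$ collisions. By (E2), $S_k/\sqrt k$ is bounded in $L^4$ and converges to a normal law with covariance $\mu(n)\bar L\sigma_Q^2$. Since $\mu(t)=\mu(n)\bar L$,
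$$\sigma_Q^2=\Sigma_Q/\mu_Q(t). \tag{5.4}$$
The series for $\Sigma_Q$ has continuous terms and converges locally uniformly, so $\sigma_Q^2$ is continuous.

### 5.2. Nonsingularity

Suppose that $Q_i\to Q_*$, where $Q_*$ is not a corner, and that $\langle\Sigma_{Q_i}u_i,u_i\rangle\to0$ for unit vectors $u_i\to u$. We derive a contradiction in four steps.

**Step 1: $f=\langle A,u\rangle$ is a coboundary for $T_{Q_*}$.** Work first at $Q_i$, with $S_k$ denoting the component along $u_i$. Represent $\mu$ as a standard family, and let $\mathcal G_j$ be generated by the curves of its $j$th image. For $j\le K$, Proposition 3.3 and Lemma 4.2(a) give
$$|\mathbb E(S_K\mid\mathcal G_j)-S_j|\lesssim Z_j^{1-\alpha}+\sum_{l<j}\lambda^{j-l}\,n\circ T^l .$$
Here $Z_j$ refers to the conditional probability on the current curve, and $\mathbb EZ_j\lesssim1$. So the right side is bounded in $L^p$, for some $p\in(1,2)$, uniformly in $i$.

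Split the martingale $\mathbb E(S_K\mid\mathcal G_j)$ into orthogonal increments over $k$ steps, and let $K\to\infty$. By stationarity,
$$\|S_k\|_p\le C+\sqrt{k\langle\Sigma_{Q_i}u_i,u_i\rangle}.$$
Fatou's lemma now shows that the Birkhoff sums of $f$ at $Q_*$ are bounded in $L^p$. By weak compactness, $f=\Phi\circ T-\Phi$ with $\Phi\in L^p$.

**Step 2: if $h(Q_*)=0$, then $u$ is tangent to the wall.** Within a step all collisions lie on one side of the vertex. Consider the unsigned angle between the flight and the common tangent. Each collision other than the first and last changes it in the same sense, by twice the tilt of the normal. Therefore $\sum|\mathbf n_k+\nabla h|\lesssim1$ over the collisions with the disk, and
$$f=2\langle u,\nabla h\rangle\sum c_k+O(1).$$

Suppose that $\langle u,\nabla h\rangle>0$; the other sign is symmetric. Then $f\ge-C_3$. A collision within distance $a$ of the vertex, with $|\varphi|\le1/10$, is followed by $\gtrsim1/a$ collisions with $|\varphi|\le1/2$. Indeed, each of them changes $\varphi$ by $O(a)$ and the position by $O(a^2)$. Hence $\mu(f1_{f\ge K})\gtrsim1/K$. Taking $K=2C_3k$ gives
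$$\|S_k\|_p^p\gtrsim k\,\mu(f^p1_{f\ge K})\gtrsim k^{p-1},$$
contrary to Step 1. So in all cases $\sum|\langle\mathbf n_k,u\rangle|\lesssim1$ in each step.

**Step 3: regularity of $\Phi$.** The variation of $c_k\langle\mathbf n_k,u\rangle$ is $O(|dr_k|+|\langle\mathbf n_k,u\rangle||d\varphi_k|)$. Along a dispersing variation of an orbit segment, the transferred $u$-momentum therefore varies by at most a constant times the final $|d\theta|$. The reversed statement holds for converging variations.

Up to a constant and a sign, $\Phi$ is almost everywhere the Cesàro limit of the forward Birkhoff sums of $f$, and also of the backward ones. By Lemma A.1, it is Lipschitz on every section.

Extend $\Phi$ to the phase space so that it is constant in flight and jumps at collisions by the transferred $u$-momentum. The extension is continuous away from the vertex, since the flow is continuous through tangencies and a grazing collision transfers no momentum.

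The vector $\partial_\theta$ is the sum of a dispersing variation coming from the previous section and a converging one going to the next section, each with $|d\theta|\le1$. So $|\partial_\theta\Phi|\lesssim1$ outside a countable set of directions, and $\Phi(q,\cdot)$ is uniformly Lipschitz. Two nearby parallel flights can be joined by a slightly tilted one. Hence $\Phi$ is also Lipschitz in $q$, up to the boundary, outside any neighborhood of the vertex.

**Step 4: Fourier analysis.** Write $\Phi=\sum\Phi_k(q)e^{ik\theta}$, and identify $q$ with a complex number. Constancy in flight means that
$$\partial\Phi_k+\bar\partial\Phi_{k+2}=0 .$$
Reflection preserves $\Phi$ on the scatterers and $\Phi+\langle u,v\rangle$ on the disk. So if $\psi$ is the direction of the tangent, $\Phi_ke^{ik\psi}$ is real on the boundary for $k\ge2$.

Let $\chi$ be a real cutoff vanishing near the vertex, or $\chi=1$ if there is no vertex. Since $\psi$ decreases along the oriented boundary, Green's formula gives
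$$\|\partial(\chi\Phi_k)\|_2^2-\|\bar\partial(\chi\Phi_k)\|_2^2=-\frac k2\oint\chi^2|\Phi_k|^2\,d\psi\ge0 .$$
Thus $e_k=\|\chi\bar\partial\Phi_k\|_2$ satisfies $e_k\le e_{k+2}+2\|\Phi_k\nabla\chi\|_2$ for $k\ge2$. As $e_k\to0$, we get
$$e_3\lesssim\|\partial_\theta\Phi\|_\infty\|\nabla\chi\|_2 .$$
We can let $\chi\to1$ with $\|\nabla\chi\|_2\to0$. Hence $\partial\Phi_1=-\bar\partial\Phi_3=0$.

The equation with $k=-1$ says that $\bar\partial\Phi_1$ is purely imaginary. So $\Phi_1$ is affine on the lifted table, which is connected. Being periodic, it is constant. The first harmonic of $\Phi$ is therefore $\langle e,v\rangle$ for a constant vector $e$. The reflection condition gives $e=0$ on a scatterer and $e+u=0$ on the disk, a contradiction. ∎

### 5.3. Regularity along the wall

**Proposition 5.1.** *Near a point of $\partial\mathcal O$ that is not a corner, if $h(Q)=h(Q')\ge\upsilon>0$, then*
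$$|\sigma_Q^2-\sigma_{Q'}^2|\lesssim\upsilon^{-7/5}|Q-Q'|+\upsilon^{10}.$$

*Proof.* Put $\mathbf L\asymp\ln^2\upsilon$, $N=\upsilon^{-1/2}\mathbf L$ and $\bar\Lambda=\upsilon^{-100}$. Let $\mathrm{lg}$ now denote powers of $|\ln\upsilon|$. Let $\nu$ be normalized Lebesgue measure on the first section, so that $\nu\lesssim\mu_Q$ for all $Q$.

By Proposition 3.3 and (5.2), $\Sigma_Q$ and $\mu_Q(t)$ equal, up to $O(\upsilon^{10})$, linear combinations of expectations $\mathbb E_\nu G$. Here $G$ is as in Proposition 3.2, and the coefficients are independent of $Q$, with total size $O(\mathbf L)$. Repeat §4.5 for the frozen billiards $Q(z)$, where $Q(z)$ runs from $Q$ to $Q'$ along the level curve of $h$. Two estimates improve.

First, a translation $dQ$ contributes, at a collision with the disk, a source with
$$|dq|\lesssim|\langle dQ,\mathbf n_k\rangle|,\qquad|dv|\lesssim|dQ|+a_k|\langle dQ,\mathbf n_k\rangle| .$$
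As $dQ\perp\nabla h$, we have $|\langle dQ,\mathbf n_k\rangle|\lesssim\sqrt{D_k}\,|dQ|\le\sqrt{l_k}\,|dQ|$ for $k<n$. By Lemma 4.1, these sources have total norm $O(|dQ|\ln\Lambda)$ and change $\omega$ by $O(|dQ|\Lambda\ln\Lambda)$. So $dQ$ may be given the weight $\ln\bar\Lambda$ instead of $N$, and $\kappa=\mathrm{lg}\,|Q-Q'|$.

Second, a state with $n\ge k\ge4$ and $\Lambda\le\bar\Lambda$ has $c_1,l_1\lesssim c_2\le\mathrm{lg}\,k^{-2/3}$. Its line lies within $\mathrm{lg}\,k^{-1/3}$ of the axis of the neck. When $\mu$ is foliated by parallel segments, only a fraction $\mathrm{lg}\,k^{-1/3}$ of them contain such a state.

The law at each step is dominated by $C\mu_{Q(z)}$. The terms involving $\Gamma$, $\Lambda$ and the cuts depend on the slope only through a bounded factor, so we may estimate them with this foliation. The factor $N$ from Lemma 4.3 is then replaced by $\mathrm{lg}\sum_{k\le N}k^{-1/3}$.

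The difference of the expectations is thus at most $\mathrm{lg}\,N^{8/3}|Q-Q'|+O(\upsilon^{20})$. Since $4/3<7/5$, the claim follows from (5.4). ∎

### 5.4. Corners

If the table of a corner $Q_*$ is connected, §5.1 applies. Suppose instead that the disk at $Q_*$ seals off a pocket, and let $x=|Q-Q_*|$. For $Q\in\mathcal O$, the proof of Proposition 3.3, applied at $Q$ itself, provides $g$ with $\mu(g)=0$ and $g-\mathcal Tg=f$, where $f$ is a component of $A$. We claim that
$$\|g\|\lesssim|\ln x|/x . \tag{5.5}$$

This completes the proof of Theorem 2. Indeed, in (5.3) write $\mathcal Tg_1=\sum_{1\le i<j}\mathcal T^iA+\mathcal T^jg_1$ with $j=CH$. The family $T^j(A\mu)$ has bounded $Z$. So (5.1) gives $|\Sigma_Q|\lesssim H^3+\|g_1\|\lesssim H^3/x$.

Suppose that (5.5) fails along a sequence $Q\to Q_*$. The compactness argument of §4.6 shows that, along a subsequence, $g/\|g\|$ converges in $|\cdot|_0$ to a function $\bar g$ that is constant on each component of the table. It has mean zero, and it is nonzero by (4.7). Let $E$ be the union of the sections on which $\bar g$ is maximal. Let $\nu^+$ and $\nu^-$ be the restrictions of $\mu$ to $E\cap T^{-1}E^c$ and $E^c\cap T^{-1}E$.

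*Their common mass is $\asymp x$.* The normals at the vertices are distinct, so along a subsequence all but at most two of the gaps are $\asymp x$. Two contacts create at most one cycle of obstacles. Such a cycle is noncontractible and does not separate the torus. Hence some neck between $E$ and $E^c$ has width $\asymp x$. The flux through its shortest segment is $\asymp x$. An orbit that has crossed this segment is pushed outwards by every further collision in the neck.

*Two crossings within $j=C|\ln x|$ steps have measure $o(x)$.* Flights that cross a neck and also meet a marker have measure $O(x^{3/2})$, so we ignore them. Any other flight through a shortest segment satisfies $l_k\lesssim\sqrt x$ and $l_k\min(c_k,c_{k+1})\lesssim x$, since the crossing point is within $O(x)$ of both obstacles. Lemma 4.1(b) and its time reversal then give $c_1,c_n\lesssim x^{1/3}$.

Foliate the states whose previous collision has $c\lesssim x^{1/3}$ by the curves $\varphi=\mathrm{const}$. They form a standard family with $Z\lesssim x^{2/3}$. On any standard curve, the condition $c_1\lesssim x^{1/3}$ has length $O(x^{2/3})$. By Proposition 3.1, the measure in question is $O(jx^{4/3})$.

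Now invariance of $\mu$ gives $(\nu^+-\nu^-)(\mathcal Tg)=-\mu(f1_E)$. Hence $(\nu^+-\nu^-)(\mathcal T^jg)=O(j)$. On the other hand $Z(T^j\nu^\pm)\lesssim x$, so the same expression equals
$$\|g\|\,\bigl[(\nu^+-\nu^-)(\bar g\circ T)+o(x)\bigr]\le-x\|g\|/C .$$
Thus $x\|g\|\lesssim j$, a contradiction. ∎

## 6. Moment estimates

### 6.1. General plan

Fix $\bar\tau$ and a small $\delta$, and put $\mathcal V=V/\epsilon$. Let $\Upsilon_\delta$ be the set of $(Q,\mathcal V)$ with
$$|\mathcal V|\le1/\delta,\qquad x(Q)\ge\delta,\qquad h+|\langle\mathcal V,\nabla h\rangle|\ge\delta' .$$
Here $\delta'\le\delta$ is so small that, on a neighborhood of this set, at most one gap is below $2\delta'$. We follow the motion until time $\bar\tau/\epsilon$, or until it leaves a slightly larger set of the same kind. The localization is removed in §6.6.

Close to a wall the normal velocity is $\gtrsim\epsilon$, and each step lasts $\gtrsim1$. So there are $O(1)$ wall collisions, and
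$$\#\{\text{steps with }h\le a\}\lesssim a/\epsilon\qquad(a\ge\epsilon). \tag{6.1}$$

Up to an arbitrarily small probability, the initial measure evolves in bounded time into a standard family with bounded $Z$. To see this, use the fans $q=\mathrm{const}$, approximate their densities, and discard neighborhoods of the singular directions. The proof of Lemma 4.2(c) then brings $p''$ below $K_0$ in boundedly many steps.

We iterate this family, discarding irregular steps. Let $Z_j$ and $h_j$ be the variation of the conditional density and the least gap on the current curve. The cap is
$$N_j=\min(h_j^{-1/2}\ln^2M,\ M^{1/4}).$$
If $h_j<\delta'/4$ and the disk is moving towards the wall, call the curve *approaching*. In that case lower the cap to at most $h_j/(C_4\epsilon)$. For large $C_4$, a step then reduces $h$ only by a small fraction.

### 6.2. The collision with the wall

**Lemma 6.1.** *For every large $K$ there is $C_K$ such that the following holds for large $M$. From an approaching standard curve with $h\le K\epsilon$ one can delete a set of length at most $K^{-2}$, leaving at most $C_K$ arcs. Each arc is mapped onto a standard curve in $O(K)$ steps, with at most $C_K$ collisions and with $Z$ multiplied by at most $C_K$. At the end the disk has hit the wall once and has receded to $h\ge K\epsilon$.*

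*Proof.* It suffices to consider a sequence $M\to\infty$ along which $Q\to Q_*\in\partial\mathcal O$, the graphs $p(\theta)$ converge in $C^1$, and $h/\epsilon$ and $V/\epsilon$ converge. By Lemma 4.3, almost every point of the limit curve has a nonsingular frozen orbit for the next $CK$ steps. Choose finitely many closed arcs of such points that cover all but $K^{-2}/2$ of the length. On them, the true orbits converge uniformly to the frozen ones and have the same itineraries.

By (3.1), the time at which the disk hits the wall converges to a function of $\theta$ with derivative $p$. The time of the $k$th frozen collision has derivative $p\pm J_k\tan\varphi_k$, and $\varphi_k$ is strictly monotone. So these times coincide at finitely many points. Delete small neighborhoods of those points.

On the remaining arcs the order of all events is fixed. As a map of $\mathbf X$, reflection at the wall has bounded second derivatives, and its derivative is within $O(\epsilon)$ of an isometry of $|\cdot|_*$. The proof of Lemma 4.2 therefore applies with this one additional map. ∎

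We use the lemma as soon as an approaching curve has $h_j\le K\epsilon$, and count it as one step. Let $K\to\infty$ with $M$, so slowly that $KC_K\le\ln M$.

**Lemma 6.2.** *The discarded probability tends to zero. Moreover*
$$\mathbb E\sum_jZ_jN_j^3\lesssim M^{11/12}\ln^6M,\qquad\mathbb E\sum_jZ_j1_{h_j\le2M^{-2/5}}\lesssim M^{4/15}. \tag{6.2}$$

*Proof.* Let $\varpi_j$ be adapted weights that grow by a factor at most $3/2$ within any $j_0$ steps. Summing Proposition 3.1 gives
$$\mathbb E\sum\varpi_jZ_j\lesssim\mathbb E\sum\varpi_j+\mathbb E\,{\sum}'\varpi_jZ_j .$$
The primed sum is over the initial step and the steps that follow a wall collision.

First take $\varpi_j=(\epsilon/\hat h_j)^{1+\eta}$, where $\hat h_j=h_j$ on approaching curves and $\hat h_j=\delta'/4$ otherwise. The terms after wall collisions are absorbed by the left side. By (6.1), $\mathbb E\sum\varpi_jZ_j\lesssim K^{-\eta}$. In particular $\mathbb EZ_j\lesssim K$ just before a wall collision, and $\mathbb EZ_j\lesssim\ln M$ just after it. Hence Lemma 6.1 discards probability $O(1/K)$.

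The weights $N_j^3$ and $\min(1,M^{-4/5}h_j^{-2})$ now give (6.2). The weight $N_j$ gives $\mathbb E\sum Z_jN_j\lesssim M^{2/3}\ln^2M$. By Lemma 4.3(b), an ordinary step discards conditional probability
$$\lesssim Z_j\bigl(N_jM^{-3/4}+N_j^3/M+(\epsilon/\hat h_j)^{1+\eta}\bigr).$$
The expected sum of these bounds tends to zero. ∎

### 6.3. Tightness

Let $\mathbf L=\lceil\ln^2M\rceil$. Group the steps into blocks with independent lengths $\mathbf L+\mathrm{Bin}(\mathbf L,\frac12)$. Averaging over one length produces the operator $\mathcal T^{\mathbf L}\mathcal R^{\mathbf L}$.

Let $\mathcal G_i$ be generated by the curves and block lengths up to the start of block $i$. Let $\mathbf z_i=(Q_i,\mathcal V_i)$ be the state of the disk at that time. Let $X_i$ and $\Theta_i$ be the sums of $A$ and $t$ over block $i$. By backward contraction, $X_{i-1}$ and $\mathbf z_i$ are $\mathcal G_{i+1}$-measurable up to $O(M^{-10})$.

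The reference position $Q_*$ has to be changed $O(1)$ times. We decide each change five blocks ahead. The blocks near a change alter $\mathcal V$ by $o(1)$, and we ignore them.

Suppose that $h\ge M^{-2/5}$ at the start of block $i$. Put $\mathcal E_i=Z\epsilon N^3\ln^CM$, with $Z$ and $N$ taken at that time. For $X=X_{i+1}+\dots+X_{i+k}$ and $k\le3$, Propositions 3.2 and 3.3 and (5.3) give
$$\begin{aligned}\mathbb E(X\mid\mathcal G_i)&=O(\mathcal E_i),\\ \mathbb E(X\otimes X\mid\mathcal G_i)&=\tfrac32k\mathbf L\,\Sigma_Q+O(H^4+N\mathcal E_i),\\ \mathbb E(\Theta_{i+1}\mid\mathcal G_i)&=\tfrac32\mathbf L\,\mu_Q(t)+O(\mathcal E_i).\end{aligned} \tag{6.3}$$
Here $Q$ is a position on the current curve. By (6.2),
$$\sqrt\epsilon\;\mathbb E\sum\mathcal E_i\le M^{-1/12}\ln^CM,\qquad\epsilon\,\mathbb E\sum N\mathcal E_i\le M^{-1/6}\ln^CM . \tag{6.4}$$

Apart from reflections at the wall, (4.3) gives
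$$\mathcal V_{i+1}-\mathcal V_i=\sqrt\epsilon\,s_i\bigl(X_i+O(\epsilon N^2\mathbf L^2)\bigr).$$
Here $s_i=1+o(1)$ is the value of $Mm|v|$ at the start of block $i-2$, so it is a function of $\mathbf z_{i-2}$. The error term is covered by (6.4).

By Lemma 4.3(b), the conditional mean of $|A|$ is $O(Z_j)$. So (6.2) shows that the blocks to which (6.3) does not apply change $\mathcal V$ by $O(M^{4/15-1/3})$ in $L^1$.

For the other blocks, the variables $\sqrt\epsilon\,s_i(X_i-\mathbb E(X_i\mid\mathcal G_{i-1}))$ are martingale differences in each residue class modulo $3$, up to negligible errors. They are uniformly $o(1)$. By (6.1), (6.3) and (6.4), their brackets over any $a/\epsilon$ consecutive steps are $O(a(1+|\ln a|)^4)$, plus a term that tends to zero in probability. These martingales are therefore tight, with continuous limits. Their compensators vanish by (6.4).

Steps last $\gtrsim1$, so tightness persists in physical time. The wall collisions are boundedly many and separated in time. Hence the localized processes are tight, and the only jumps of a limit are specular reflections at $\partial\mathcal O$.

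### 6.4. Martingale property

Let $f\in C^3_c(\mathcal O\times\mathbb R^2)$, and put
$$\mathcal Lf=\langle\mathcal V,\nabla_Qf\rangle+\tfrac12\sigma_Q^2:\nabla_{\mathcal V}^2f .$$
With $X'=X_{i-2}+X_{i-1}$, Taylor's formula gives
$$\begin{aligned}f(\mathbf z_{i+1})-f(\mathbf z_i)={}&\sqrt\epsilon\,s_i\langle\nabla_{\mathcal V}f(\mathbf z_{i-2}),X_i\rangle+\epsilon\,\Theta_i\langle\mathcal V,\nabla_Qf\rangle(\mathbf z_{i-4})\\&+\tfrac\epsilon2\nabla_{\mathcal V}^2f(\mathbf z_{i-4}):\bigl[(X'+X_i)^{\otimes2}-X'^{\otimes2}\bigr]+o(\epsilon).\end{aligned}$$
Condition the first two terms on $\mathcal G_{i-1}$ and the third on $\mathcal G_{i-3}$. By (6.3) and (5.4), the result agrees with the conditional expectation of $\epsilon\,\Theta_i\mathcal Lf(\mathbf z_{i-4})$. The sum of all errors tends to zero in $L^1$, by (6.4) and because $\mathbf L\to\infty$.

So every limit solves the martingale problem for $\mathcal L$ between its wall collisions. The matrix $\sigma_Q^2=O(H^3)$ is integrable along its paths. Every limit therefore solves (2.1) until it leaves $\Upsilon_\delta$.

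### 6.5. Uniqueness for the stochastic differential equation

Inside $\mathcal O$, uniqueness follows from Theorem 2, (E3) and localization. It remains to show that a solution leaving a given wall point with a given transversal velocity has only one possible law.

Let $s$ be the arclength coordinate along the wall, and use $h$ as time. Locally the equation becomes
$$ds=b(h,s,\mathbf V)\,dh,\qquad d\mathbf V=\mathsf S(h,s,\mathbf V)\,d\mathbf B,\qquad\mathsf S=\langle\mathbf V,\nabla h\rangle^{-1/2}\sigma_Q .$$
Extend the coefficients by clamping $(s,\mathbf V)$ to a small neighborhood. Then $b$ is Lipschitz. The matrix $\mathsf S$ is uniformly positive definite and $O(H^{3/2})$-Lipschitz in $\mathbf V$. In $s$ it obeys the bound of Proposition 5.1, because the square root is Lipschitz on uniformly positive matrices.

For small $\upsilon$, mollify $\mathsf S$ in $s$ at scale $(h\wedge\upsilon)^{10}$. The result $\mathsf S_\upsilon$ is within $O(\upsilon^8)$ of $\mathsf S$ and is $O((h\wedge\upsilon)^{-7/5})$-Lipschitz in $s$. Two processes with the same starting point satisfy $|\Delta s|\lesssim h\sup|\Delta\mathbf V|$, and $h^{2-14/5}+H^3$ is integrable at $0$. So the mollified equation has a unique strong solution.

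Given any solution $(s,\mathbf V)$, let $(\tilde s,\tilde{\mathbf V})$ solve the mollified equation with the same $\mathbf B$ and with the additional drift $\upsilon^{-3}(\mathbf V-\tilde{\mathbf V})1_{h>\upsilon}$. On $[0,\upsilon]$, Gronwall's inequality gives $\mathbb E\sup|\Delta\mathbf V|^2\lesssim\upsilon^{16}$. For $h>\upsilon$, put $e(h)=\mathbb E(|\Delta s|^2+\upsilon^3|\Delta\mathbf V|^2)$. Since $3>14/5$, Itô's formula gives
$$e'+\tfrac12\,\mathbb E|\Delta\mathbf V|^2\le Ce+C\upsilon^{16}.$$
Hence $\mathbb E\int(|\Delta s|^2+|\Delta\mathbf V|^2)\,dh\lesssim\upsilon^{16}$.

The additional drift has expected energy $O(\upsilon^{10})$. By Girsanov's theorem and Pinsker's inequality, the law of $(\tilde s,\tilde{\mathbf V})$ is within $O(\upsilon^5)$, in total variation, of the law of the mollified solution. So the law of $(s,\mathbf V)$ is the limit of the mollified laws, and it is unique.

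Concatenating at successive wall collisions gives uniqueness up to the exit from $\Upsilon_\delta$. Letting $\delta\to0$, we obtain a Markov process with a lifetime $\zeta$, and convergence to it before $\zeta$.

### 6.6. The lifetime is infinite

The particle system preserves $dQ\,dV\,dq\,d\theta$, and the area available to $q$ does not depend on $Q$. Start the limit process from Lebesgue measure on a compact subset of $\mathcal O\times\mathbb R^2$. By the convergence just proved and Fatou's lemma, its occupation measure up to $\bar\tau\wedge\zeta$ is at most $\bar\tau\,dQ\,d\mathbf V$. We exclude in turn the three ways of leaving every $\Upsilon_\delta$.

*Large speed.* Stop when $|\mathbf V|=R$. The occupation density of $Q$ then has bounded integral and is $O(R^2)$. By Theorem 2, $\sigma^2\in L^{3/2}(\mathcal O)$, so Hölder's inequality gives $\mathbb E\int\operatorname{tr}\sigma^2\,d\tau\lesssim R^{4/3}$. Reflections preserve $|\mathbf V|$. By Itô's formula, the speed $R$ is therefore reached with probability $O(R^{-2/3})$.

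*Corners.* Let $\chi$ be a smooth even bump function, equal to $1$ near $0$, and put $f=\chi(|Q-Q_*|/\varrho)$ for a corner $Q_*$. On $\{|\mathbf V|\le R\}$ we have $\int(f+|\mathcal Lf|)=O(\varrho)$. By Dynkin's formula, the probability of reaching $\{f=1\}$ tends to zero with $\varrho$.

*Grazing.* Away from the corners, take $f=\chi(h/\varrho^2)\,\chi(\langle\mathbf V,\nabla h\rangle/\varrho)$. This function does not jump at reflections. On $\{|\mathbf V|\le R\}$ its support has volume $O(\varrho^3)$, and $|\mathcal Lf|\lesssim\varrho^{-2}H^3$ there. So again $\int(f+|\mathcal Lf|)\to0$.

Thus $\zeta=\infty$ almost surely, for almost every starting point. By (E3), a process started at any interior point spends almost all of a short initial time interval at such points. The Markov property then gives $\zeta=\infty$ for every starting point. Theorem 1 is proved. ∎

## 7. Open problems

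Our bound $O(|\ln h|^3)$ on $\sigma_Q^2$ near a wall is probably not sharp. The adiabatic invariant suggests that the normal component grows like $|\ln h|$ while the tangential one stays bounded.

We do not treat times of order $M$, over which the two particles should share their energy. The disk would then hit the walls about $\sqrt M$ times, and one would need quantitative estimates near grazing collisions and corners.

## Appendix. A Lipschitz form of the Hopf argument

Fix a frozen billiard with $Q\in\bar{\mathcal O}$. Stable and unstable curves are cut at tangencies with markers as well as with obstacles. In a section, their slopes lie in $[-R_0,-d_0]$ and $[d_0,R_0]$ respectively.

**Lemma A.1.** *Let $\Phi=\Phi^s=\Phi^u$ almost everywhere on a section. Suppose that $\Phi^s$ is $K$-Lipschitz on almost every stable curve, and $\Phi^u$ on almost every unstable curve. Then $\Phi$ agrees almost everywhere with a $CK$-Lipschitz function.*

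*Proof.* Let $\mathcal S_k^+$ be the set of states with a tangency in the next $k$ flights. It is a finite union of decreasing curves. Define $\mathcal S_k^-$ by time reversal.

*Tail bound.* Consider the points at distance more than $\varrho$ from $\mathcal S_k^+$ whose stable curve does not extend a distance $\varrho$ in both directions. We claim that they have measure at most $\varepsilon_k\varrho$, where $\varepsilon_k\to0$.

Stable curves are limits of pullbacks of decreasing segments. Along such a pullback, conservation of $\omega$ gives $\dot J|dq|+J|dv|\lesssim1$. So the line of a later flight moves by $O(\varrho/J)$. If the pullback is cut in that flight, the line is within $O(\varrho/J)$ of a tangent to a nearby obstacle or marker. The lines within $a$ of such tangents have measure $O(a)$.

After $i$ returns to the section we have $J\gtrsim\lambda^{-i}$. After $k$ collisions, Lemma 4.1(c) gives $J\ge J^{(k)}$, where $J^{(k)}\to\infty$. For fixed $i$, the flight determines the initial state, and this correspondence preserves area. The measure in question is therefore $\lesssim\varrho\sum_i\min(\lambda^i,1/J^{(k)})$, as claimed.

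*Good squares.* Divide the section into squares of side $\varrho$. Choose $B$ so that a stable and an unstable curve intersect whenever they meet adjacent squares and extend $B\varrho$ in both directions. Fix $B'\gg B$.

Call a square *exceptional* if a tenth of it lies in the sets of the tail bound, taken at scale $B\varrho$ or $B'\varrho$ and in either direction of time. There are $O(\varepsilon_k/\varrho)$ exceptional squares. Call any other square *good* if it is farther than $2B\varrho$ from $\mathcal S_k^\pm$.

Most points of a good square have long stable and unstable curves. Consider a typical long unstable curve that meets a good square or one of its neighbors. By (E1), it crosses almost all of those stable curves at points where $\Phi^s=\Phi^u$. Its values are therefore within $CK\varrho$ of the median of $\Phi$ on the square. In particular, the medians of adjacent good squares differ by at most $CK\varrho$.

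*Rows.* Discard the rows within $2B'\varrho$ of an exceptional square. They form a fraction $O(\varepsilon_k)$. Also discard the rows in which two curves of $\mathcal S_k^\pm$ pass within $CB'\varrho$ of each other, unless they belong to the same family and pass within $\varrho$. These form a fraction $o(1)$ as $\varrho\to0$.

In a remaining row, a curve of $\mathcal S_k^+$ can be crossed along a typical unstable curve of length $B'\varrho$, which joins good squares on its two sides. A curve of $\mathcal S_k^-$ can be crossed along a stable curve in the same way. So the medians along the row are $CK$-Lipschitz, up to $O_k(K\varrho)$.

The medians converge to $\Phi$ almost everywhere. Let $\varrho\to0$ and then $k\to\infty$, and repeat the argument for columns. ∎

**Corollary A.2.** *The billiard is ergodic on each component of the interior of the table.*

*Proof.* By Lemma A.1 with $K=0$, Birkhoff averages of continuous functions are constant on each section. Hence so are all invariant functions. Since $d_0$ can be arbitrarily small, they are locally constant in the interior of the phase space. ∎
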